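# Convergence of the hypersymplectic flow with a circle symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hypersymplectic flow on a closed 4-manifold, started from any circle-invariant hypersymplectic structure, exists for all time and converges exponentially to a hyperkähler triple. No pull-back by diffeomorphisms is needed. Fine, He and Yao proved convergence modulo diffeomorphisms for $\mathbb T^3$-invariant structures in symmetric normal form. We also prove two results without symmetry: the matrix $Q$ of the triple is uniformly bounded along every hypersymplectic flow, and the flow converges whenever the forms stay bounded in $C^0$.

## 1. Introduction

Let $X$ be a closed connected 4-manifold. A *hypersymplectic structure* is a triple $\omega=(\omega_1,\omega_2,\omega_3)$ of closed 2-forms all of whose non-zero linear combinations are symplectic. It determines an orientation and a metric $g$, with volume form $\mu$, such that the $\omega_i$ are self-dual and
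$$\omega_i\wedge\omega_j=2Q_{ij}\,\mu,\qquad Q>0,\qquad \det Q=1 .$$
We call $\omega$ *hyperkähler* if $Q$ is constant. The $\omega_i$ are then parallel.

The *hypersymplectic flow* of Fine and Yao [FY1] is
$$\partial_t\omega=d\tau,\qquad \tau=Q\,d^*(Q^{-1}\omega).$$
It is a reduction of the $G_2$-Laplacian flow and has a unique solution on a maximal interval $[0,T)$ [BX, FY1]. We say that it *converges exponentially* if $T=\infty$ and there are a hyperkähler triple $\omega_\infty$ cohomologous to $\omega(0)$ and a constant $\lambda>0$ with
$$\|\omega(t)-\omega_\infty\|_{C^k(g(0))}\le C_ke^{-\lambda t}\qquad\text{for every }k.$$

### Previous results

Convergence of the flow was known in the following cases.

* Initial data close to a hyperkähler triple, by Lotay–Wei [LW2]; see also [LL].
* Structures of Kähler type, by Picard–Suan [PS].
* Structures on $\mathbb T^4$ of the form $\omega_i=\alpha_{ij}(x_0)\,dx_0\wedge dx_j+\frac12\epsilon_{ijk}\,dx_j\wedge dx_k$. Huang–Wang–Yao [HWY] treated diagonal $\alpha$, and Fine–He–Yao [FHY1] treated symmetric $\alpha$. These structures are $\mathbb T^3$-invariant, and the convergence is modulo diffeomorphisms.

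Without symmetry, Fine and Yao proved that the flow extends while its torsion is bounded [FY1]. They also proved long-time existence when $Q(0)$ is $C^0$-close to the identity, and convergence under long-time existence together with further geometric bounds [FY2].

Donaldson's conjecture [D1] asks only for *some* deformation to a hyperkähler triple. Fine–He–Yao [FHY2] proved it for circle-invariant structures by linear interpolation, without the flow. A proof in general has been announced in [O], which we do not use. The existence of such a deformation does not determine the behaviour of the flow.

### New results

**Theorem A.** *If $\omega(0)$ is invariant under a non-trivial circle action on $X$, then the hypersymplectic flow exists for all time and converges exponentially to a flat hyperkähler triple.*

This improves the main theorem of [FHY1] in three ways. The symmetry drops from $\mathbb T^3$ to $S^1$, no normal form is assumed, and the flow itself converges, at an exponential rate.

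The automorphism group of $\omega(0)$ is a compact Lie group, so Theorem A covers every hypersymplectic structure with infinite automorphism group. In this class $Q$ can be an arbitrary smooth function of three periodic variables (Remark 5.2).

The next two theorems assume no symmetry.

**Theorem B.** *Along every hypersymplectic flow on $X$, and for every $\xi\in\mathbb R^3$, the function $t\mapsto\max_X \xi^TQ\xi$ is non-increasing. In particular $Q$ and $Q^{-1}$ are bounded on $X\times[0,T)$. Moreover $\int_0^T\!\int_X|dQ|^2\mu\,dt<\infty$.*

**Theorem C.** *A hypersymplectic flow on $X$ converges exponentially if and only if $\sup_{t<T}\|\omega(t)\|_{C^0(g(0))}<\infty$.*

We do not prove convergence for arbitrary initial data. Theorem C reduces that problem to a $C^0$ estimate.

Section 2 proves Theorem B and constructs functions of $Q$ that are strict subsolutions of the heat equation. Section 3 turns these into a modulus of continuity for $Q$. Section 4 deduces convergence from derivative bounds. Sections 5 and 6 prove those bounds in the settings of Theorems A and C.

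**Notation.** We write $\Box=\partial_t-\Delta_{g(t)}$, $(Q^{ij})=Q^{-1}$ and $\mathcal T=Q^{ij}\langle\tau_i,\tau_j\rangle$. The space of positive definite symmetric $3\times3$ matrices of determinant one is $\mathcal P$. The symbol $\asymp$ means comparable up to uniform constants. Repeated indices are summed, except in Lemma 2.2 and Proposition 2.3.

## 2. A maximum principle for $Q$

Let $P$ be a constant matrix with $\det P=\pm1$. Replacing $\omega$ by $P\omega$ leaves $g$ unchanged and replaces $(Q,\tau)$ by $(PQP^T,P\tau)$. It therefore maps solutions to solutions.

After possibly replacing $\omega$ by $-\omega$, we can use $P\in SL(3,\mathbb R)$ to arrange, at any given point and time, that
$$Q=I,\qquad\omega_i=e^0\wedge e^i+\tfrac12\epsilon_{ijk}e^j\wedge e^k$$
in an oriented orthonormal coframe. We call this a *normalised point*. It suffices to check $SL(3,\mathbb R)$-covariant identities at such points. One example is
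$$g(u,v)\,\mu=\tfrac16\epsilon^{ijk}\,\iota_u\omega_i\wedge\iota_v\omega_j\wedge\omega_k.\tag{2.1}$$

For a 1-form $a$ put $J_ia=*(a\wedge\omega_i)$. Since $d^*=-*d*$ and $d\omega=0$, we have
$$\tau_i=Q^{kl}J_l\,dQ_{ik}.$$
At a normalised point the $J_i$ are orthogonal and satisfy
$$J_iJ_j=-\delta_{ij}+\epsilon_{ijk}J_k,\qquad \langle J_ia,b\rangle\mu=a\wedge b\wedge\omega_i.$$
The matrix $dQ$ is symmetric and trace-free there, so
$$J_1\tau_1+J_2\tau_2+J_3\tau_3=0\quad\text{at a normalised point}.\tag{2.2}$$

The following formulas go back to [FY1]. We derive them because the exact constants matter.

**Lemma 2.1.** *Along the flow,*
$$\partial_t\mu=\tfrac13\mathcal T\mu,\qquad \Box Q_{ij}=-Q^{kl}\langle dQ_{ik},dQ_{jl}\rangle+\langle\tau_i,\tau_j\rangle-\tfrac13\mathcal TQ_{ij},\tag{2.3}$$
$$\nabla\omega_i=\tfrac12\big(Q^{jk}dQ_{ik}+\epsilon^{ljk}Q_{il}\tau_k\big)\otimes\omega_j.\tag{2.4}$$

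*Proof.* The quaternion relations give the following identities at normalised points, and hence everywhere:
$$\tau_i\wedge\omega_j=*dQ_{ij}+\epsilon^{mkl}Q_{jm}\,dQ_{ik}\wedge\omega_l,$$
$$\big(\langle\tau_i,\tau_j\rangle-Q^{kl}\langle dQ_{ik},dQ_{jl}\rangle\big)\mu=\epsilon^{mkl}dQ_{jm}\wedge dQ_{ik}\wedge\omega_l .$$
Apply $d$ to the first and use the second. This gives
$$\partial_t(Q_{ij}\mu)=\tfrac12d(\tau_i\wedge\omega_j+\tau_j\wedge\omega_i)=\big(\Delta Q_{ij}-Q^{kl}\langle dQ_{ik},dQ_{jl}\rangle+\langle\tau_i,\tau_j\rangle\big)\mu .$$
Contract with $Q^{ij}$. Since $\partial_t\log\det Q=\Delta\log\det Q=0$, we get $3\partial_t\mu=\mathcal T\mu$, and (2.3) follows.

The bundle $\Lambda^+$ is parallel and $\langle\omega_i,\omega_j\rangle=2Q_{ij}$. So at a normalised point
$$\nabla\omega_i=(\tfrac12dQ_{ij}+\epsilon_{ijk}a_k)\otimes\omega_j$$
for some 1-forms $a_k$. Write $a_1=J_1b_1$, and similarly for $a_2,a_3$. Then $d\omega=0$ becomes $b_2+b_3=\frac12J_1\tau_1$ and its cyclic permutations. By (2.2), the unique solution is $a_k=\frac12\tau_k$. ∎

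The key inequality is the following.

**Lemma 2.2.** *At a point where $Q=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$, put $q_{ik}=dQ_{ik}/\sqrt{\lambda_i\lambda_k}$. Then for each $i$,*
$$\lambda_i^{-1}\,\Box Q_{ii}\le |q_{ii}|\sum_{k\ne i}|q_{ik}| .$$

*Proof.* After a constant diagonal change we may assume $Q=I$ at the point. Take $i=1$. By (2.2), $|\tau_1|^2\le2(|\tau_2|^2+|\tau_3|^2)$, so $\mathcal T\ge\frac32|\tau_1|^2$.

Put $a=J_1q_{11}$, $b=J_2q_{12}$ and $c=J_3q_{13}$, so that $\tau_1=a+b+c$. By (2.3),
$$\begin{aligned}\Box Q_{11}&\le-|a|^2-|b|^2-|c|^2+\tfrac12|a+b+c|^2\\&=-\tfrac12|a|^2+\langle a,b+c\rangle-\tfrac12|b-c|^2\ \le\ |a|(|b|+|c|).\qquad∎\end{aligned}$$

**Proposition 2.3.** *Let $\mathcal K\subset\mathcal P$ be compact. There are an integer $p\geq 2$ and a constant $c>0$ such that, for all $A\in\mathcal K$, the function $F_A(Q)=\operatorname{tr}\big((A^{-1}Q)^p\big)$ satisfies*
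$$\Box F_A(Q)\le-c\,|dQ|^2\quad\text{wherever }Q\in\mathcal K.\tag{2.5}$$
*Moreover,*
$$F_A(Q)-3\asymp|Q-A|^2\qquad(A,Q\in\mathcal K).\tag{2.6}$$

*Proof.* Replace $\omega$ by $A^{-1/2}\omega$. Then $A=I$, and the ratios of the eigenvalues of $Q$ are at most some $\kappa=\kappa(\mathcal K)$. After a constant rotation, $Q$ is diagonal at the point considered. There
$$\frac1p\Box\operatorname{tr}Q^p=\sum_i\lambda_i^{p-1}\Box Q_{ii}-\sum_{i,k}\sum_{m=1}^{p-1}\lambda_i^m\lambda_k^{p-m}|q_{ik}|^2 .$$
For $k\neq i$ keep only the term $m=p-1$. By Lemma 2.2,
$$\begin{aligned}\frac1p\Box\operatorname{tr}Q^p&\le\sum_i\lambda_i^p\Big[-(p-1)|q_{ii}|^2+\sum_{k\ne i}\big(|q_{ii}||q_{ik}|-\kappa^{-1}|q_{ik}|^2\big)\Big]\\&\le-\sum_i\lambda_i^p\Big[(p-1-\kappa)|q_{ii}|^2+\frac1{2\kappa}\sum_{k\ne i}|q_{ik}|^2\Big].\end{aligned}$$
Any $p\ge\kappa+2$ gives (2.5).

For (2.6), write $\lambda_i=e^{s_i}$ with $\sum s_i=0$. Then $\operatorname{tr}Q^p-3=\sum_i(e^{ps_i}-1-ps_i)\asymp\sum_i s_i^2$. ∎

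**Proof of Theorem B.** Consider a spatial maximum point of $\xi^TQ\xi$. Normalise so that $Q=I$ there and $\xi$ is a multiple of the first basis vector. Then $q_{11}=0$, so Lemma 2.2 gives $\partial_tQ_{11}\le\Delta Q_{11}\le0$. This holds at every spatial maximum point, so the locally Lipschitz function $\max_X\xi^TQ\xi$ is non-increasing. As $\det Q=1$, the values of $Q$ lie in a compact set $\mathcal K\subset\mathcal P$.

The matrix $\int_XQ\mu$ is cohomological, hence constant in time. Since $\operatorname{tr}Q\ge3$, (2.3) gives
$$\operatorname{Vol}g(0)\le\operatorname{Vol}g(t)\le\tfrac13\int_X\operatorname{tr}Q\,\mu=\text{const}.\tag{2.7}$$
Hence $\int_0^T\!\int_X\mathcal T\mu\,dt<\infty$. The last assertion follows by integrating in time the inequality
$$\frac d{dt}\int_X F_A(Q)\mu\le\int_X\big(-c|dQ|^2+C\mathcal T\big)\mu .\qquad∎$$

From now on $Q_\infty\in\mathcal P$ denotes the multiple of $\int_XQ\mu$ with determinant one. We fix a compact $\mathcal K\subset\mathcal P$ containing $Q_\infty$ and all values of $Q$, and the corresponding exponent $p$. We also fix $T_0\in(0,T)$. Note that $\mathcal T\le C|dQ|^2$.

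## 3. A continuity estimate

Combining strict subsolutions with a weak Harnack inequality is a classical method for harmonic maps and related systems; see for example [Ca]. Here the coefficient of $\partial_t$ is a time-dependent weight with no assumed pointwise bounds, and its evolution has a source of size $|DQ|^2$. We adapt Moser's method [M], using $F_A(Q)$ to absorb this source.

Let $n\in\{3,4\}$. Write $D$ for the Euclidean spatial derivative, and $V_B$ for the mean of a function $V$ over a ball $B$. On a cylinder in $\mathbb R^n\times\mathbb R$, consider a smooth $\mathcal K$-valued map $Q$, smooth functions $V>0$ and $E$, and an operator with smooth coefficients
$$L=V\partial_t-a_{ij}\partial_i\partial_j-b_i\partial_i .$$
We call these data an *admissible system* if the following hold for some constants $\Theta,\varepsilon_0>0$.

**(H1)** $\Theta^{-1}I\le a\le\Theta I$, $\ 0\le E\le\Theta|DQ|^2$, and $LF_A(Q)\le-\Theta^{-1}|DQ|^2$ for all $A\in\mathcal K$.

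**(H2)** For smooth $f(x,t)$ and smooth compactly supported $\phi(x)$,
$$\Big|\frac d{dt}\int Vf\phi-\int\phi\,(Lf+Ef)\Big|\le\Theta\int\big(|Df||D\phi|+|f||D^2\phi|\big).$$

**(H3)** At each time, and for each ball $B$ in the domain,
$$\frac1{|B|}\int_B\Big[(V/V_B)^{n/2+\varepsilon_0}+(V/V_B)^{-\varepsilon_0}\Big]\le\Theta .$$

In this section constants depend only on $\mathcal K,p,\Theta,\varepsilon_0$, unless stated otherwise. We write $|Df|_a^2=a_{ij}\partial_if\partial_jf$, so that $L\psi(f)=\psi'Lf-\psi''|Df|_a^2$.

Put $\alpha=2-n/(n/2+\varepsilon_0)>0$. For measurable $S\subset B$, (H3) and Hölder's inequality give
$$c\Big(\frac{|S|}{|B|}\Big)^{1+1/\varepsilon_0}\le\frac{\int_SV}{\int_BV}\le C\Big(\frac{|S|}{|B|}\Big)^{(n-2+\alpha)/n}.\tag{3.1}$$
Given a centre and a time $t_0$, define the time scale $m(r)=(r/4)^2V_{B_r}(t_0)$. By (3.1),
$$m(r)\le C(r/R)^\alpha m(R)\qquad(r\le R).\tag{3.2}$$

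Call a system *normalised* if it is defined on $B_4\times[-1,0]$ and $V_{B_4}(0)=1$. A system on $B_r\times[t_0-m(r),t_0]$ can be normalised as follows. Map the cylinder onto $B_4\times[-1,0]$ by translation and scaling, divide $V$ by $V_{B_r}(t_0)$, and multiply $L$ and $E$ by $(r/4)^2$. This preserves (H1)–(H3) with the same constants.

**Lemma 3.1.** *There are $\gamma\in(0,\frac12)$ and a smooth function $w$ with $1\le w\le C$ such that the following hold. Let $0\le\zeta(x)\le1$ be a cut-off function, and put $R_\zeta=|D\zeta|^2+|D^2\zeta|$.*

*(a) For every smooth $f>0$,*
$$\frac d{dt}\int Vwf\zeta^2\le\int w\zeta^2\Big(Lf+(1-\gamma)\frac{|Df|_a^2}f\Big)+C\int fR_\zeta .$$

*(b) If $u\ge0$ and $Lu\ge0$, then*
$$\frac d{dt}\int V\frac u{1+u}\,\zeta^2\ge-C\int R_\zeta .$$

*Proof.* (a) Fix $A\in\mathcal K$ and put $F=F_A(Q)$. By (H1) there is $\beta>0$ with $LF\le-\beta(E+|DF|_a^2)$. Set $h=F/\beta$ and $w=e^h$. Then
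$$Lw+Ew\le-(1+\beta^2)\,w|Dh|_a^2 .$$
Choose $\gamma$ with $(1-2\gamma)^{-1}=1+\beta^2/2$. The product rule and Young's inequality give
$$\begin{aligned}L(wf)+Ewf&\le w\big(Lf+2|Dh|_a|Df|_a-(1+\beta^2)f|Dh|_a^2\big)\\&\le w\Big(Lf+(1-2\gamma)\frac{|Df|_a^2}f-\frac{\beta^2}2f|Dh|_a^2\Big).\end{aligned}$$
Apply (H2) to $wf$ with $\phi=\zeta^2$. By Young's inequality again, the right side of (H2) is at most
$$\int w\zeta^2\Big(\gamma\frac{|Df|_a^2}f+\frac{\beta^2}2f|Dh|_a^2\Big)+C\int fR_\zeta .$$
Adding the two estimates proves (a).

(b) The function $f=u/(1+u)$ satisfies $0\le f\le1$ and
$$Lf\ge2(1+u)^{-3}|Du|_a^2\ge2|Df|_a^2.$$
Apply (H2) with $\phi=\zeta^2$, and use $E\ge0$ and Young's inequality. ∎

**Lemma 3.2.** *There is $\sigma_0\in(0,1)$ such that every normalised admissible system satisfies*
$$V_{B_4}(t)\asymp1,\qquad\int_{B_4}\big(V^{n/2+\varepsilon_0}+V^{-\varepsilon_0}\big)\le C\qquad(-\sigma_0\le t\le0).$$

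*Proof.* Take $\zeta$ supported in $B_4$ and equal to $1$ on $B_3$. By (3.1), both $\int V\zeta^2$ and $\int Vw\zeta^2$ are comparable to $V_{B_4}(t)$. Lemma 3.1 with $u=1$ and $f=1$ gives
$$\frac d{dt}\int V\zeta^2\ge-C,\qquad \frac d{dt}\int Vw\zeta^2\le C .$$
Integrating from $t$ to $0$ gives $c-C|t|\le V_{B_4}(t)\le C$. Now use (H3). ∎

**Lemma 3.3 (growth lemma).** *For each $\delta>0$ there are $\sigma\in(0,\sigma_0]$ and $\eta>0$ such that the following holds for every normalised admissible system. Suppose that $u\geq 0$ is smooth, that $Lu\ge0$ on $B_4\times[-\sigma,0]$, and that*
$$|\{x\in B_1:u(x,-\sigma)\ge1\}|\ge\delta|B_1| .$$
*Then $u\ge\eta$ on $B_1\times[-\sigma/4,0]$.*

*Proof.* In this proof constants may also depend on $\delta$.

*Step 1: positivity persists on a set of definite measure.* Take $\zeta$ supported in $B_2$ and equal to $1$ on $B_1$. By (3.1) and Lemma 3.2, the integral $\int V\frac u{1+u}\zeta^2$ is at least $2c_1>0$ at time $-\sigma$, where $c_1$ is independent of $\sigma\le\sigma_0$. By Lemma 3.1(b) we can fix $\sigma$ so small that it is at least $c_1$ on all of $[-\sigma,0]$.

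The set $\{u<\ell\}$ contributes at most $C\ell$ to this integral. By (3.1) there is therefore $\ell=\ell(\delta)>0$ with
$$|\{x\in B_2:u(x,t)\ge\ell\}|\ge\ell\qquad(-\sigma\le t\le0).\tag{3.3}$$

*Step 2: a logarithmic estimate.* For $\varepsilon\in(0,1)$, to be chosen later, put
$$v=\log\Big(1+\frac1{u+\varepsilon}\Big),\qquad H=\log\Big(1+\frac1\varepsilon\Big),$$
so that $0<v\le H$. The constants below do not depend on $\varepsilon$.

Since $e^{-v}$ is a concave increasing function of $u$, we have $Le^{-v}\ge0$. Equivalently, $Lv\le-|Dv|_a^2$. Apply Lemma 3.1(a) with $f=1+v$ and $\zeta=1$ on $B_3$, and integrate in time. This gives
$$\int_{-\sigma}^0\int_{B_3}|Dv|^2\le C(1+H).$$
On the set in (3.3) we have $v\le C$. The Poincaré inequality on each time slice then gives the same bound for $\int_{-\sigma}^0\int_{B_3}v^2$. Thus $z=(1+v)/(1+H)$ satisfies
$$0<z\le1,\qquad Lz\le0,\qquad\int_{-\sigma}^0\int_{B_3}z^2\le\frac C{1+H}.\tag{3.4}$$

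*Step 3: iteration.* Let $q\ge q_0:=2/\gamma$ and $f=z^q$. Then $Lf\le-(1-1/q)|Df|_a^2/f$, so
$$Lf+(1-\gamma)|Df|_a^2/f\le-2\gamma|Dz^{q/2}|_a^2 .$$
Put
$$Z_k=B_{1+2^{-k}}\times[-\tfrac\sigma4(1+2^{-k}),0],\qquad d\nu=(1+V)\,dx\,dt.$$
Choose standard cut-offs $\zeta(x)$ and $\chi(t)$ whose product is $1$ on $Z_{k+1}$ and vanishes near the parabolic boundary of $Z_k$. Set $G=\chi\zeta z^{q/2}$. Multiplying Lemma 3.1(a) by $\chi^2$ and integrating in time gives
$$\sup_t\int VG^2+\iint|DG|^2\le C4^k\int_{Z_k}z^q\,d\nu,\tag{3.5}$$
with $C$ independent of $q$ and $k$.

For small $\vartheta>0$ define $s$ by $1/s=2/n-\vartheta$. At each time, Hölder's inequality gives
$$\int(1+V)G^{2+2\vartheta}\le\Big(\int VG^2\Big)^{\vartheta}\,\|G\|^2_{L^{2n/(n-2)}}\,\big\|V^{-\vartheta}+V^{1-\vartheta}\big\|_{L^s(B_4)} .$$
As $\vartheta\to0$ we have $s\vartheta\to0$ and $s(1-\vartheta)\to n/2$. By Lemma 3.2 we can therefore fix $\vartheta$ so that the last factor is bounded. The Sobolev inequality and (3.5) now yield
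$$\int_{Z_{k+1}}z^{q(1+\vartheta)}d\nu\le\Big(C4^k\int_{Z_k}z^q\,d\nu\Big)^{1+\vartheta}.$$
Iterate with $q=q_0(1+\vartheta)^k$. Then use the $L^{3/2}$ bound on $V$ and (3.4):
$$\sup_{B_1\times[-\sigma/4,0]}z^{q_0}\le C\int_{Z_0}z^{q_0}d\nu\le C\Big(\iint_{Z_0}z^{3q_0}\Big)^{1/3}\le C(1+H)^{-1/3}.$$

Fix $\varepsilon$ so small that this forces $z\le\frac12$, and hence $v\le H/2$, on $B_1\times[-\sigma/4,0]$. Since $v$ is a fixed continuous function of $u$ that equals $H$ at $u=0$, we obtain $u\ge\eta>0$ there. ∎

**Proposition 3.4.** *For each $\varepsilon>0$ there is $\rho>0$ such that, for every admissible system on $B_R\times[t_0-m(R),t_0]$, the oscillation of $Q(\cdot,t_0)$ on $B_{\rho R}$ is at most $C\sqrt\varepsilon$.*

*Proof.* Choose $A_1,\dots,A_N\in\mathcal K$ such that the sets $\{F_{A_j}<3+\varepsilon\}$ cover $\mathcal K$. Take $\sigma$ and $\eta$ from Lemma 3.3 with $\delta=1/N$. By (3.2) there is $\rho_0\in(0,\frac14]$ with $m(\rho_0r)\le m(r)/4$ for all $r\le R$. Put
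$$r_k=\rho_0^kR,\qquad \mathcal C_k=B_{r_k}\times[t_0-\sigma m(r_k),t_0],\qquad M_j(k)=\sup_{\mathcal C_k}F_{A_j}(Q).$$
Each $M_j(k)$ is non-increasing in $k$ and lies in $[3,C]$.

At the initial time of $\mathcal C_k$ there is an index $j$ such that $F_{A_j}(Q)<3+\varepsilon$ on a fraction at least $1/N$ of $B_{r_k/4}$. Suppose that $M_j(k)\ge3+2\varepsilon$. After normalising, Lemma 3.3 applies to $u=(M_j(k)-F_{A_j}(Q))/\varepsilon$ and gives
$$M_j(k+1)\le M_j(k)-\eta\varepsilon .$$
This can happen for at most $CN/(\eta\varepsilon)$ values of $k$. So $M_j(k)<3+2\varepsilon$ for some $j$ and some $k\le CN/(\eta\varepsilon)+1$. By (2.6), $|Q-A_j|^2\le C\varepsilon$ on $\mathcal C_k$. ∎

## 4. From derivative bounds to exponential convergence

We use the extension theorem of Fine and Yao [FY1]: *if $T<\infty$, then $\mathcal T$ is unbounded on $X\times[0,T)$.*

We also use two interpolation inequalities for a tensor $S$ on a closed Riemannian manifold:
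$$\|\nabla S\|_\infty^2\le C\|S\|_\infty\|\nabla^2S\|_\infty,\qquad\|\nabla^kS\|_\infty^2\le C_k\|S\|_\infty\|\nabla^{2k}S\|_\infty .\tag{4.1}$$
The first is Landau's inequality along geodesics, and the second follows from it by iteration. The constants do not depend on the metric.

Finally, the curvature of the bundle $\Lambda^+$ determines the Ricci tensor. Differentiating (2.4) and using Theorem B, we therefore get
$$|\mathrm{Ric}|\le C\big(|\nabla dQ|+|dQ|^2\big).\tag{4.2}$$

**Proposition 4.1.** *Suppose that $\operatorname{diam}(X,g(t))$ and each $|\nabla^kQ|_{g(t)}$ are bounded for $t\in[T_0,T)$. Then the flow converges exponentially.*

*Proof.* The function $\mathcal T$ is bounded, so $T=\infty$. The Ricci curvature is bounded by (4.2), the diameter is bounded, and the volume is bounded below. So the metrics $g(t)$ satisfy a uniform Poincaré inequality [LY]. By Bishop–Gromov, balls of radius $r\le1$ have volume at least $cr^4$.

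Put $e(t)=\int_X|dQ|^2\mu$ and $f=F_{Q_\infty}(Q)-3\asymp|Q-Q_\infty|^2$. The mean of $Q$ is $sQ_\infty$ for some $s=s(t)>0$, so $\int|Q-sQ_\infty|^2\mu\le Ce$. At every point,
$$|s-1|\le|s^3-1|=|\det(sQ_\infty)-\det Q|\le C|Q-sQ_\infty| .$$
Hence
$$\int_Xf\mu\le Ce(t).\tag{4.3}$$
The bound on $|dQ|$ and the lower bound on volumes of balls give
$$\|Q-Q_\infty\|_\infty^6\le C\int_Xf\mu .\tag{4.4}$$

By Theorem B, $e(t_k)\to0$ along some sequence $t_k\to\infty$. So $\max f(t_k)\to0$ by (4.3) and (4.4). By (2.5), $\max f$ is non-increasing, and therefore $f\to0$ uniformly. For large $t$ it follows that
$$\frac d{dt}\int_Xf\mu\le\int_X\big(-c|dQ|^2+\tfrac13\mathcal Tf\big)\mu\le-\frac c2e(t)\le-c'\int_Xf\mu .$$
By (4.4), $\|Q-Q_\infty\|_\infty\le Ce^{-2\lambda t}$ for some $\lambda>0$. By (4.1), $|\nabla^k(Q-Q_\infty)|\le C_ke^{-\lambda t}$ for all $k$.

By (2.4), all covariant derivatives of $\omega$ are bounded. From $\partial_t\omega=d\tau$, (2.1) and (2.3) we conclude that
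$$|\nabla^k\partial_t\omega|_{g(t)}+|\nabla^k\partial_tg|_{g(t)}\le C_ke^{-\lambda t}.$$
Integrating in time shows that the metrics $g(t)$ are uniformly equivalent. The time derivative of the Levi-Civita connection is linear in $\nabla\partial_tg$. So, by induction on the order, $\nabla^{g(t)}-\nabla^{g(0)}$ is bounded with all its derivatives.

Thus $\|\partial_t\omega\|_{C^k(g(0))}\le C_ke^{-\lambda t}$, and $\omega(t)$ converges at this rate to a cohomologous closed triple $\omega_\infty$. The limit satisfies $\omega_{\infty,i}\wedge\omega_{\infty,j}=2(Q_\infty)_{ij}\mu_\infty$ with $\mu_\infty\ge\mu(0)$, so it is hyperkähler. ∎

## 5. Proof of Theorem A

### The flow in moment map coordinates

After dividing by its kernel, we may assume that the action is effective. By [FHY2], an effective circle action preserving a hypersymplectic structure on a closed 4-manifold is free, and the manifold is diffeomorphic to $\mathbb T^4$. Let $K$ be the generator, with period $1$. By uniqueness, $\omega(t)$ is invariant for all $t$.

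The forms $\iota_K\omega_i$ descend to a closed coframe on $X/S^1$. The dual vector fields commute, so at $t=0$ there are a lattice $\Gamma$ and a diffeomorphism
$$x:X/S^1\to\mathbb R^3/\Gamma\qquad\text{with}\qquad dx_i=\iota_K\omega_i.$$
Let $x$ evolve by $\partial_tx_i=-\tau_i(K)$. Since $\iota_Kd\tau_i=-d(\tau_i(K))$, the identity $dx_i=\iota_K\omega_i$ persists. Thus $x(t)$ is a local diffeomorphism homotopic to $x(0)$. It is therefore a diffeomorphism onto the *fixed* torus $\mathbb R^3/\Gamma$.

Put $V=|K|^{-2}$, $\theta=Vg(K,\cdot)$ and $\partial_i=\partial/\partial x_i$. We have Donaldson's generalised Gibbons–Hawking form [D2, FHY2]:
$$\begin{gathered}\omega_i=\theta\wedge dx_i+\tfrac12VQ_{il}\,\epsilon^{ljk}dx_j\wedge dx_k,\\ g=V^{-1}\theta^2+VQ^{ij}dx_idx_j,\qquad\mu=V\theta\wedge dx_1\wedge dx_2\wedge dx_3 .\end{gathered}\tag{5.1}$$
We also have
$$\tau_i(K)=-V^{-1}\partial_jQ_{ij}.\tag{5.2}$$
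To check these covariant formulas, work at a normalised point and choose the frame so that $K=|K|e_0$. Then $\theta=e^0/|K|$, $dx_i=|K|e^i$ and $(J_ke^l)(e_0)=-\delta_{kl}$, from which (5.1) and (5.2) follow.

The equations $d\omega_i=0$ say that
$$d\theta=-\tfrac12\partial_l(VQ_{il})\,\epsilon^{ijk}dx_j\wedge dx_k .\tag{5.3}$$
Applying $d$ gives
$$\partial_i\partial_j(VQ_{ij})=0.\tag{5.4}$$

From now on we regard invariant functions as $\Gamma$-periodic functions of $(x,t)\in\mathbb R^3\times[0,T)$, and $\partial_t$ is taken at fixed $x$. By (5.2), the time derivative at a fixed point of $X$ is $\partial_t+V^{-1}(\partial_jQ_{ij})\partial_i$. By (5.1), $\Delta f=V^{-1}\partial_i(Q_{ij}\partial_jf)$. The first-order terms cancel, so
$$L:=V\Box=V\partial_t-Q_{ij}\partial_i\partial_j .$$
Put $E=\frac13V\mathcal T$. The equations (2.3) become
$$LQ=\mathcal B(Q,DQ),\qquad\partial_tV+\partial_i\partial_jQ_{ij}=E(Q,DQ).\tag{5.5}$$
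The second equation comes from differentiating $\int_X\phi(x(t))\,\mu=\int_{\mathbb R^3/\Gamma}\phi V\,dx$ for test functions $\phi$.

Here $\mathcal B$ and $E$ are quadratic forms in $DQ$ whose coefficients are smooth functions of $Q$ alone. Indeed, in an orthonormal coframe adapted to (5.1), the components of $dQ$ and $\tau$ are $V^{-1/2}$ times such linear forms in $DQ$. In particular, (5.4) and (5.5) are preserved by the normalisation of Section 3.

### Admissibility

Condition (H1) holds with $a=Q$, by Theorem B and Proposition 2.3, because $V|dQ|_g^2\asymp|DQ|^2$.

Condition (H2) follows from (5.5) by integrating by parts twice:
$$\frac d{dt}\int Vf\phi=\int\phi\,(Lf+Ef)-\int Q_{ij}\big(2\,\partial_if\,\partial_j\phi+f\,\partial_i\partial_j\phi\big).$$

For (H3) we use a theorem of Fabes and Stroock [FS, §2]. *If $(a_{ij})$ is smooth and uniformly elliptic on $\mathbb R^n$, and $V>0$ solves $\partial_i\partial_j(a_{ij}V)=0$, then $V\,dx$ is a doubling measure and*
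$$\Big(\frac1{|B|}\int_BV^{n/(n-1)}\Big)^{(n-1)/n}\le CV_B\qquad\text{for all balls }B .$$
*The constants depend only on $n$ and the ellipticity constants.*

By (5.4) and Theorem B this applies at each time, with uniform constants. For $n=3$ the exponent $n/(n-1)$ equals $n/2$, and Gehring's lemma [G] improves it to $n/2+\varepsilon_0$. A doubling weight satisfying a reverse Hölder inequality belongs to some Muckenhoupt class $A_q$, with controlled constants [CF]. This gives the bound on a small negative power of $V$, and proves (H3).

So the system is admissible on $\mathbb R^3\times[0,T)$. By (2.7), $\int_{\mathbb R^3/\Gamma}V\,dx\asymp1$. Hence (3.2) gives
$$m(r)\le Cr^\alpha\qquad(r\le1),\tag{5.6}$$
uniformly in the centre and the time. Proposition 3.4 therefore applies with one fixed radius $R$ at all times $t_0\ge T_0$. We conclude:
$$\text{the maps }Q(\cdot,t),\ T_0\le t<T,\text{ are uniformly equicontinuous on }\mathbb R^3.\tag{5.7}$$

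### Derivative estimates

**Lemma 5.1.** *Suppose a normalised admissible system solves (5.4) and (5.5) and has $|DQ|\le1$. Then on $B_1\times\{0\}$ we have $V\asymp1$ and $|D^kQ|+|D^kV|\le C_k$ for every $k$.*

*Proof.* By Lemma 3.2 and (3.1), $V_{B_3}(t)\asymp1$ for $-\sigma_0\le t\le0$. Equation (5.4) reads
$$\partial_i\big(Q_{ij}\partial_jV+(\partial_jQ_{ij})V\big)=0,$$
which has bounded coefficients. The elliptic Harnack inequality [GT, §8.8] gives $V\asymp1$ on $B_3\times[-\sigma_0,0]$.

Use (5.4) to eliminate $\partial_i\partial_jQ_{ij}$ from (5.5). This gives
$$\begin{aligned}(\partial_t-V^{-1}Q_{ij}\partial_i\partial_j)\,Q&=V^{-1}\mathcal B,\\ \big(\partial_t-V^{-1}Q_{ij}\partial_i\partial_j-2V^{-1}(\partial_jQ_{ij})\partial_i\big)V&=E .\end{aligned}$$
So $V$ and each entry of $Q$ solve scalar uniformly parabolic equations with bounded coefficients and bounded right-hand sides.

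We apply the standard interior estimates [Li] on successively smaller cylinders. By the Krylov–Safonov theorem, $Q$ and $V$ are Hölder continuous, and hence so are the leading coefficients. The $W^{2,1}_q$ estimates for large $q$ then show that $DQ$ and $DV$ are Hölder continuous. Schauder estimates and differentiation of the equations give all higher derivatives. ∎

We claim that $|DQ|$ is bounded on $\mathbb R^3\times[0,T)$. If not, there are points $(y_k,t_k)$ with $t_k\to T$ and
$$r_k^{-1}:=|DQ|(y_k,t_k)=\max_{\mathbb R^3\times[0,t_k]}|DQ|\to\infty .$$
By (5.6), for large $k$ the cylinder $B_{4r_k}(y_k)\times[t_k-m(4r_k),t_k]$ lies in the domain. After normalising it we have $|DQ|\le1$, with equality at $(0,0)$. Lemma 5.1 bounds $D^2Q$ on $B_1\times\{0\}$, so $Q$ has oscillation at least $c>0$ there.

In the original variables, $Q(\cdot,t_k)$ therefore has oscillation at least $c$ on $B_{r_k}(y_k)$. This contradicts (5.7) and proves the claim.

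Now fix $r>0$ so small that $r\sup|DQ|\le1$ and $m(4r)\le T_0$ at every centre and time. For this fixed $r$, (3.1) and the volume bounds give $V_{B_{4r}}\asymp1$. By Lemma 5.1, $V\asymp1$ and all spatial derivatives of $Q$ and $V$ are bounded on $\mathbb R^3\times[T_0,T)$.

Consider the coframe $(\theta,dx_1,dx_2,dx_3)$. By (5.1) and (5.3), its structure functions and the coefficients of $g$ and $g^{-1}$ in it are bounded with all derivatives. Hence each $|\nabla^kQ|_{g(t)}$ is bounded. The quotient metric is uniformly equivalent to the flat metric on $\mathbb R^3/\Gamma$, and the orbits have length $V^{-1/2}$. So the diameter is bounded too.

Proposition 4.1 now gives exponential convergence. The limit metric is a Ricci-flat metric on $\mathbb T^4$, and so is flat. ∎

**Remark 5.2.** Every smooth map $Q:\mathbb R^3/\Gamma\to\mathcal P$ occurs as initial data in Theorem A. Equation (5.4) has a positive periodic solution $V$, namely the invariant density of the operator $Q_{ij}\partial_i\partial_j$. The right side of (5.3) is then closed with zero periods. It is therefore the curvature of a connection $\theta$ on the trivial circle bundle, and (5.1) defines an invariant hypersymplectic structure.

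## 6. Proof of Theorem C

A convergent flow is bounded in $C^0$. Conversely, suppose that $\omega(t)$ is bounded in $C^0(g(0))$. Since $\mu(t)\ge\mu(0)$, formula (2.1) gives $g(t)\le Cg(0)$. Using $\mu(t)\ge\mu(0)$ again, we obtain
$$C^{-1}g(0)\le g(t)\le Cg(0).\tag{6.1}$$

In the charts of a fixed finite atlas put
$$V=\sqrt{\det g},\qquad a=Vg^{-1},\qquad L=V\Box=V\partial_t-\partial_i(a_{ij}\partial_j\,\cdot\,),\qquad E=\partial_tV=\tfrac13V\mathcal T .$$
This system is admissible with $n=4$. Condition (H1) follows from (6.1) and Proposition 2.3, (H2) follows by integration by parts, and (H3) holds because $V\asymp1$. By Proposition 3.4, the maps $Q(\cdot,t)$ for $T_0\le t<T$ are uniformly equicontinuous on $(X,g(0))$.

We now bound the curvature by a blow-up argument, following the scheme of [FY1]. On $X\times\mathbb T^3$, the form $ds^1\wedge ds^2\wedge ds^3-ds^i\wedge\omega_i$ solves the $G_2$-Laplacian flow. Its metric and torsion are [FY1]
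$$\mathbf g=g+Q_{ij}ds^ids^j,\qquad \mathbf T=-\tfrac12ds^i\wedge\tau_i.$$
Let $\Lambda(t)=\max\big(|\mathbf{Rm}|^2+|\nabla\mathbf T|^2\big)^{1/2}$, computed with $\mathbf g$. These expressions, (2.4) and Theorem B give
$$\Lambda(t)\le C\max_X\big(|\mathrm{Rm}_g|+|\nabla dQ|+|dQ|^2\big).\tag{6.2}$$

The Shi-type estimates of Lotay and Wei [LW1] state that *if $\Lambda\le M$ on $[t-1/M,t]$, then $|\nabla^k\mathbf{Rm}|\le C_kM^{1+k/2}$ at time $t$.* We claim that under the same hypothesis, at time $t$,
$$|\nabla^k\mathrm{Rm}_g|\le C_kM^{1+k/2},\qquad|\nabla^kQ|\le C_kM^{k/2}.\tag{6.3}$$

The slice $X\times\{0\}$ is a component of the fixed set of the isometry $s\mapsto-s$. It is therefore totally geodesic, which gives the first bound.

For the second, consider the Killing field $Z=\xi^i\partial/\partial s^i$ with $|\xi|=1$. It has bounded length by Theorem B, and $\nabla^2Z$ is a contraction of $\mathbf{Rm}\otimes Z$. By (4.1), $|\nabla Z|\le CM^{1/2}$, and by induction $|\nabla^kZ|\le C_kM^{k/2}$. Since $\xi^TQ\xi=|Z|^2$, restriction to the slice proves (6.3).

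Suppose that $\Lambda$ is unbounded on $[0,T)$. Choose $t_j\to T$ with
$$M_j=\Lambda(t_j)=\max_{[0,t_j]}\Lambda\to\infty,$$
and put $g_j=M_jg(t_j)$. By (6.3), the curvature of $g_j$ and the map $Q(\cdot,t_j)$ are bounded with all their $g_j$-covariant derivatives.

By equicontinuity and (6.1), the oscillation of $Q(\cdot,t_j)$ on unit $g_j$-balls tends to zero uniformly. Taylor's formula along geodesics gives $|dQ|_{g_j}\to0$ uniformly, and then (4.1) gives $|\nabla dQ|_{g_j}\to0$. Hence $|\mathrm{Ric}(g_j)|\to0$ by (4.2). By (6.2), there are points $p_j$ with $|\mathrm{Rm}(g_j)|(p_j)\ge c>0$.

By (6.1), unit $g_j$-balls have volume bounded below, so the injectivity radii are bounded below [CGT]. A subsequence of $(X,g_j,p_j)$ therefore converges smoothly to a complete Ricci-flat 4-manifold $N$ that is not flat. The pointed manifolds $(X,M_jg(0),p_j)$ converge to $\mathbb R^4$. So by (6.1) and Arzelà–Ascoli, $N$ is bi-Lipschitz homeomorphic to $\mathbb R^4$. In particular, it has Euclidean volume growth.

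A complete Ricci-flat 4-manifold with Euclidean volume growth has $\int|\mathrm{Rm}|^2<\infty$ by Cheeger–Naber [CN]. By Bando–Kasue–Nakajima [BKN], it is then asymptotically locally Euclidean, with end modelled on $\mathbb R^4/G$ for a finite group $G$ acting freely on $S^3$. Since $N$ is homeomorphic to $\mathbb R^4$, it is simply connected at infinity, so $G$ is trivial. The asymptotic volume ratio of $N$ is thus $1$, and $N$ is flat by Bishop–Gromov. This is a contradiction.

Hence $\Lambda\le M$ on $[0,T)$ for some $M\ge1/T_0$. By (6.1) and (6.3), the hypotheses of Proposition 4.1 hold, and the flow converges exponentially. ∎

## References

[BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).

[BX] R. Bryant, F. Xu, *Laplacian flow for closed $G_2$-structures: short time behavior*, arXiv:1101.2004.

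[Ca] L. Caffarelli, *Regularity theorems for weak solutions of some nonlinear systems*, Comm. Pure Appl. Math. 35 (1982).

[CF] R. Coifman, C. Fefferman, *Weighted norm inequalities for maximal functions and singular integrals*, Studia Math. 51 (1974).

[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

[D1] S. Donaldson, *Two-forms on four-manifolds and elliptic equations*, in Inspired by S. S. Chern, World Scientific, 2006.

[D2] S. Donaldson, *Boundary value problems in dimensions 7, 4 and 3 related to exceptional holonomy*, in Geometry and Physics, Vol. I, Oxford University Press, 2018.

[FHY1] J. Fine, W. He, C. Yao, *Convergence of the hypersymplectic flow on $\mathbb T^4$ with $\mathbb T^3$-symmetry*, J. London Math. Soc. 111 (2025); arXiv:2404.15016.

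[FHY2] J. Fine, W. He, C. Yao, *Hypersymplectic structures invariant under an effective circle action*, arXiv:2503.05272.

[FS] E. Fabes, D. Stroock, *The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations*, Duke Math. J. 51 (1984).

[FY1] J. Fine, C. Yao, *Hypersymplectic 4-manifolds, the $G_2$-Laplacian flow, and extension assuming bounded scalar curvature*, Duke Math. J. 167 (2018).

[FY2] J. Fine, C. Yao, *A report on the hypersymplectic flow*, arXiv:2001.11755.

[G] F. Gehring, *The $L^p$-integrability of the partial derivatives of a quasiconformal mapping*, Acta Math. 130 (1973).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HWY] H. Huang, Y. Wang, C. Yao, *Cohomogeneity-one $G_2$-Laplacian flow on the 7-torus*, J. London Math. Soc. 98 (2018).

[Li] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

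[LL] C. Li, Y. Li, *$C^0$ stability of torsion-free $G_2$ structures along the Laplacian flow*, arXiv:2611.26144.

[LW1] J. Lotay, Y. Wei, *Laplacian flow for closed $G_2$ structures: Shi-type estimates, uniqueness and compactness*, Geom. Funct. Anal. 27 (2017).

[LW2] J. Lotay, Y. Wei, *Stability of torsion-free $G_2$ structures along the Laplacian flow*, J. Differential Geom. 111 (2019).

[LY] P. Li, S.-T. Yau, *Estimates of eigenvalues of a compact Riemannian manifold*, Proc. Sympos. Pure Math. 36 (1980).

[M] J. Moser, *A Harnack inequality for parabolic differential equations*, Comm. Pure Appl. Math. 17 (1964).

[O] OpenAI, *Deforming hypersymplectic four-manifolds to hyperkähler triples*, preprint, September 2026, github.com/openai/math.

[PS] S. Picard, C. Suan, *Flows of $G_2$-structures associated to Calabi–Yau manifolds*, Math. Res. Lett. 31 (2024).
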